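\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage[bookmarksnumbered=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{assumption}[definition]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
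\newcommand{\bT}{\overline{\mathcal{T}}}
\newcommand{\eFM}{e_{\mathrm{FM}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Metallic ferromagnetism in the low-density\\ double-exchange model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider electrons on $\Z^d$ that are coupled by Hund's rule to a quantum spin $S\ge 1/2$ at every site. We prove that, in every dimension and at every sufficiently small positive density, all translation-invariant ground states are mixtures of fully polarized Fermi seas, provided the exchange splitting exceeds a constant times the Fermi energy. This confirms Zener's double-exchange mechanism for quantum spins in the thermodynamic limit, with nearest-neighbor hopping and finite couplings. The proof uses a scale-by-scale factorization of particle-hole pairs, similar to one in the theory of the dilute Fermi gas. Its main new step is an approximate Pauli principle for electrons dressed by spin waves, with an error that vanishes in the ferromagnetic state.
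\end{abstract}

\tableofcontents

\section{Introduction and main result}

Deriving the ferromagnetism of a metal from a microscopic Hamiltonian is a long-standing problem in mathematical physics; see \cite{Tas} for a survey. In the Hubbard model, saturated ferromagnetism is known for one hole at infinite repulsion \cite{Nag}, and for flat or nearly flat bands at special fillings \cite{Mie,Tas95}. The metallic examples in more than one dimension given in \cite{LLW,TT} need specially designed hopping terms and infinite couplings. This paper concerns the standard model of a fully polarized metal, the double-exchange (or ferromagnetic Kondo lattice) model. We shall determine its ground states at low density.

Each site $x\in\Z^d$ carries a quantum spin $\bS_x$ of size $S$ and electron annihilation operators $c_x=(c_{x\uparrow},c_{x\downarrow})^T$. The formal Hamiltonian is
\begin{equation}\label{eq:H}
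H=\sum_{\langle x,y\rangle}(c_x-c_y)^*(c_x-c_y)-J\sum_x\bS_x\cdot\mathbf s_x+U\sum_x n_{x\uparrow}n_{x\downarrow}.
\end{equation}
Here the first sum runs over nearest-neighbor bonds, $\mathbf s_x=\frac12c_x^*\boldsymbol\sigma c_x$, and $n_{x\alpha}=c^*_{x\alpha}c_{x\alpha}$. There is no direct interaction between the localized spins.

We work in infinite volume and write $\int$ for the normalized integral over $k\in[-\pi,\pi]^d$. A translation-invariant state $\omega$ of the quasi-local algebra has a momentum distribution $0\le n(k)\le2$, summed over spin. Its density is $\int n$ and its energy per site is
\[
e(\omega)=\int\varepsilon\,n-J\,\omega(\bS_0\cdot\mathbf s_0)+U\,\omega(n_{0\uparrow}n_{0\downarrow}),\qquad \varepsilon(k)=2\sum_{i=1}^d(1-\cos k_i).
\]
A \emph{ground state} at density $\rho$ is a minimizer of $e$ among translation-invariant states of that density.

For $0<\rho<1$, define the Fermi energy $\mu=k_F^2$ and the Fermi sea $F=\{\varepsilon<\mu\}$ by $\int_F1=\rho$. Thus $\rho\asymp k_F^d$. For a unit vector $\mathbf n$, let $\omega_{\mathbf n}$ be the state in which all localized spins point along $\mathbf n$ and the electrons fill $F$ with spin $\mathbf n$. Its energy is
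\[
\eFM(\rho)=\int_F\varepsilon-\tfrac12JS\rho .
\]
Following Zener \cite{Zen}, Anderson and Hasegawa \cite{AH} and de Gennes \cite{dG} argued that the electrons align the spins in order to lower their kinetic energy. This is the basis of the theory of the manganites \cite{DHM}. The argument is semiclassical. For quantum spins, variational calculations \cite{BE} indicate that $\omega_{\mathbf n}$ can be unstable at intermediate densities, even if $J=\infty$.

Rigorous results on ferromagnetism in the Kondo lattice cover the chain at $J=\infty$ \cite{Kubo} and a single conduction electron \cite{STU}. For classical spins and $J=\infty$, the minimality of $\omega_{\mathbf n}$ follows from the argument of Berezin, Li and Yau \cite{Ber,LY}, which was applied to lattice fermions in \cite{FLU}; we recall it in Section~\ref{sec:key}. To our knowledge, the problem has remained open for quantum spins at any positive density in $d\ge2$.

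\begin{assumption}\label{ass}
The parameters satisfy $d\ge1$, $S\in\{\frac12,1,\frac32,\dots\}$, $J>0$ and $U\ge0$.
\end{assumption}

\begin{theorem}[Saturated ferromagnetism]\label{thm}
There are constants $\rho_0,c_0,C_0>0$, depending only on $d$, with the following property. Let Assumption~\ref{ass} hold, and let
\[
0<\rho\le\rho_0,\qquad JS\ge C_0k_F^2 .
\]
Then every translation-invariant state $\omega$ of density $\rho$ satisfies, for all $y\ne0$,
\begin{equation}\label{eq:main}
e(\omega)\ge\eFM(\rho)+\frac{c_0\,\rho\,k_F^2}{1+k_F^2|y|^2}\left(1-\frac{\omega(\bS_0\cdot\bS_y)}{S^2}\right).
\end{equation}
The ground states are exactly the mixtures of the states $\omega_{\mathbf n}$. In particular, every ground state has $\omega(\bS_x\cdot\bS_y)=S^2$ for all $x\ne y$, and $n=\one_F$.
\end{theorem}

The ground states therefore have both saturated magnetization and a Fermi surface. The coupling $J$ may be much smaller than the band width. The condition on $J$ is optimal up to the value of $C_0$: if $U=0$ and $JS<k_F^2$, moving a few electrons from the Fermi surface to the bottom of the band with reversed spin lowers the energy.

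The theorem also applies to ground states on tori of side $L$ whose densities tend to $\rho$. After averaging over translations, each of their limit points has energy at most $\eFM(\rho)$. Hence $L^{-d}\sum_x\langle\bS_x\cdot\bS_{x+y}\rangle\to S^2$ for every fixed $y\ne0$. We make no claim about the total spin on a finite torus, nor about higher densities, $J<0$ or positive temperature. The constants are not optimized.

Our integral over energy scales resembles, and takes its notation from, a step in the proof of the Huang--Yang formula by Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1}. They treat particle-hole pairs as bosons and write the Bethe--Goldstone denominator as an integral over an auxiliary parameter $t$. The pair operators then factorize into particle kernels $u^t$ and hole kernels $v^t$, which can be estimated in configuration space uniformly in the volume. In our problem the bosons are spin waves. We represent each Fourier band of the spin field by products $u^tv^t$, and bound it by the particles and holes at scale $t$. Lower bounds are obtained by isolating squares, as in \cite{CHN,GHNS2}.

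There is one essential difference. An asymptotic expansion of the energy, however precise, cannot exclude a very slow twist of the spins. Every error term must therefore vanish in the states $\omega_{\mathbf n}$. We achieve this by conditioning on a measurement of randomly sampled pairs of spins. This step is in the spirit of quantum de Finetti theorems \cite{Ren}, but no such theorem is used.

\bigskip
\noindent{\bf Organization of the paper.} Section~\ref{sec:ingr} introduces the objects of the proof and explains the strategy. Section~\ref{sec:prel} collects operator identities and an a priori bound on the alignment of electrons with spins. The main technical step is Proposition~\ref{pro:pauli} in Section~\ref{sec:pauli}. In Section~\ref{sec:stiff} we use it to bound the number of holes from below and to extract the spin stiffness. Section~\ref{sec:concl} completes the proof of Theorem~\ref{thm}. The appendix contains the bounds on the kernels.

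\section{Main ingredients in the proof}\label{sec:ingr}

We fix a translation-invariant state $\omega$ of density $\rho$, and assume throughout that $k_F$ is small and $JS\ge\mu$. Constants $C,c>0$ depend only on $d$ and on fixed cut-off functions, unless a subscript says otherwise. We write $\xi=\varepsilon-\mu$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The translate of a kernel $a$ is $a_x=a(\cdot-x)$.

\subsection{Spin exchange operators}

We regard each $\bS_x$ as a sum of $2S$ spins $1/2$ restricted to their symmetric subspace, and extend $\omega$ accordingly. Let $\boldsymbol\tau_x$ be the Pauli matrices of the first of these spins. No other constituent will be used. Let $\psi\in\fH$ be the GNS vector of the extended state.

For $f\in\ell^2(\Z^d)$ we view $c(f)=\sum_x\overline{f(x)}c_x$ as a column of two operators. It maps $\fH$ to $\C^2\otimes\fH$, and $\|c(f)\psi\|^2=\int|\hat f|^2n$. We call this factor $\C^2$ the \emph{auxiliary spin}. Define
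\[
P_y=\tfrac12(1+\boldsymbol\sigma\cdot\boldsymbol\tau_y),\qquad Q_y=1-P_y,\qquad \Lambda_{yz}=\tfrac12(1-\boldsymbol\tau_y\cdot\boldsymbol\tau_z)\quad(y\ne z),\qquad\Lambda_{yy}=0 .
\]
The unitary $P_y$ exchanges the auxiliary spin with the spin $y$, and $1-\Lambda_{yz}$ exchanges the spins $y$ and $z$. Both $Q_y/2$ and $\Lambda_{yz}/2$ are orthogonal projections. We also view $P_y$ and $Q_y$ as $2\times2$ matrices of operators. The trace $\tr$ and the transpose $T$ refer to the matrix indices only.

For $y\ne0$ we have $\omega(\Lambda_{0y})=\frac12(1-S^{-2}\omega(\bS_0\cdot\bS_y))$. Moreover,
\[
-\omega(\bS_0\cdot\mathbf s_0)=S\,\omega(c_0^*Q_0c_0)-\tfrac12S\rho .
\]
We measure the energy of the particles outside $F$, the Hund energy, and the twist of the spins by the nonnegative numbers
\[
\cK=\frac1{\rho\mu}\int_{F^c}\xi\,n,\qquad\cD=\frac{JS}{\rho\mu}\,\omega(c_0^*Q_0c_0),\qquad\cT=\sup_y\frac{\omega(\Lambda_{0y})}{\langle k_Fy\rangle^2}.
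\]

\subsection{Particle and hole kernels}

\begin{definition}[Kernels]
A kernel of scale $s\ge1$ is a function $a$ on $\Z^d$ with $\hat a=\eta(s\xi/\mu)$, where $\eta\in C_c^\infty(\R)$ is real and does not depend on $s$. Such kernels are real and even. Fix $0\le\zeta\in C_c^\infty((1,2))$ with $\int_1^2\zeta(r)^2r^{-2}dr=1$. The hole kernel $v^t$ and the hole density $h(t)$ at scale $t\ge1$ are
\[
\hat v^t=\zeta(-t\xi/\mu),\qquad h(t)=\frac1\rho\int(\hat v^t)^2(1-n).
\]
\end{definition}

The kernels $v^t$, and the particle kernels $u^t$ in Section~\ref{sec:stiff}, play the role of the exponential kernels of \cite{GHNS1}. Since $\int_1^\infty(\hat v^t)^2t^{-2}dt=\mu^{-1}|\xi|\one_F$ and $U\ge0$,
\begin{equation}\label{eq:Delta}
\Delta:=\frac{e(\omega)-\eFM(\rho)}{\rho\mu}\ge\cK+\cD+\int_1^\infty h(t)\frac{dt}{t^2}.
\end{equation}
The difficulty is that $h(t)$ has no sign, because $n(k)$ may exceed $1$. Set
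\[
\cV=\int_1^\infty|h(t)|\frac{dt}{t^2},\qquad\cE=\cK+\cD+\cV+\cT .
\]
Note that $\cE<\infty$. Our goal is to prove that $\cE\le C\Delta$.

\subsection{The dressed annihilation operator}

Given $t\ge1$ and $\kappa\ge2$, let
\[
\ell=t/k_F,\qquad t'=t/\kappa,\qquad\ell'=\ell/\kappa .
\]
We call the pair $(t,\kappa)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\kappa^{34}\le\ell\qquad\text{and}\qquad t'\ge\mu/(JS).
\end{equation}

Fix an even Schwartz function $\Phi\ge0$ on $\R^d$ with $\hat\Phi(0)=1$ and $\hat\Phi$ supported in the unit ball. For $\lambda\ge1$ and $x\in\Z^d$ put $\phi^\lambda(x)=\lambda^{-d}\Phi(x/\lambda)$. By Poisson summation, $\phi^\lambda$ gives weight exactly $M^{-d}$ to every coset of $M\Z^d$, for each integer $1\le M\le\lambda$. We abbreviate $\phi=\phi^{\ell'}$. The average twist at length $\lambda$ is
\[
\bT(\lambda)=\sum_y(\phi^\lambda*\phi^\lambda)(y)\,\omega(\Lambda_{0y}).
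\]

With $m=d+3$, define two probability distributions on $\Z^d$ by
\[
p\propto\langle\cdot/\ell\rangle^{-4m},\qquad\pi\propto\phi^\ell*\langle\cdot/\ell\rangle^{-m}.
\]
Then $\pi(x)\asymp\ell^{-d}\langle x/\ell\rangle^{-m}$, and $\pi$ gives weight $M^{-d}$ to every coset of $M\Z^d$ if $M\le\ell$. Let $x_0\sim p$ and $z\sim\pi$ be independent, and let $\E$ denote expectation. We cut the hole wave packet centered at $x_0$ into pieces,
\[
g=v^t_{x_0},\qquad g^y=\phi_y\,g,\qquad\sum_yg^y=g .
\]

The spin $z$ serves as a reference direction. Write $\fH=\C^2\otimes\fH_z$, with the spin $z$ as first factor, and $\psi=(\psi^z_\uparrow,\psi^z_\downarrow)$. For a column $X$ of operators commuting with $\boldsymbol\tau_z$, put
\[
X^*\psi^z=\sum_\alpha X_\alpha^*\psi^z_\alpha\in\fH_z .
\]
For instance, $\|c(g)^*\psi^z\|^2$ measures the holes in the orbital $g$ whose spin is parallel to the spin $z$.

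\begin{definition}[Dressed operator]\label{def:B}
For admissible $(t,\kappa)$ we define
\[
D=\sum_{y\ne z}Q_y\,c(g^y),\qquad B=c(g)-D=c(g^z)+\sum_{y\ne z}P_y\,c(g^y),
\]
as well as
\[
\cR(t,\kappa)=\frac1\rho\,\E\|B^*\psi^z\|^2,\qquad\cL=\E\sum_y\langle g,g^y\rangle\,\omega(\Lambda_{yz}).
\]
\end{definition}

All sums converge in norm, since $\sum_y\|g^y\|\le\|g\|_{\ell^1}<\infty$.

\subsection{Key estimates}\label{sec:key}

This subsection is motivation only. Suppose that the spins are classical and $J=\infty$. Then $P_x$ is a rank-one projection on $\C^2$, and $c_x=P_xc_x$. The Pauli principle bounds the occupation of the orbital $g$, summed over spin, by $\sum_xg(x)^2\tr P_x=\|g\|^2$. Hence $n\le1$ and $h\ge0$. This is the Berezin--Li--Yau argument.

For quantum spins, the average of $P_y$ over a block of size $\ell'$ behaves classically up to errors of order $(\ell')^{-d}$. These errors do not vanish in $\omega_{\mathbf n}$, so the argument must be changed.

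\medskip
\noindent{\bf Step 1.} The number of electrons in $g$ with spin opposite to the spin $z$ is $\langle c(g)\psi,Q_zc(g)\psi\rangle$. We show that on average it is at most $\cL$, up to an error $C\kappa^{-1/2}\rho t\cE$. To do so we test whether many sampled pairs of spins are all in triplet states. If the test fails, the semiclassical error is acceptable, because the probability of failure is proportional to $\cT$. If it succeeds, the twist is small and we can expand around the Fermi sea.

\medskip
\noindent{\bf Step 2.} Expanding the square $\|B^*\psi^z\|^2$, we find that the terms $\cL$ cancel, so that $h(t)\ge\cR-C\kappa^{-1/2}t\cE$. If $\kappa$ grows like a small power of $t$, the error is integrable in \eqref{eq:Delta}.

\medskip
\noindent{\bf Step 3.} The anticommutator of $B^*$ with the annihilation operator of a particle outside $F$ is a spin wave. This bounds $\cT$ in terms of $\cR$ and $\cK$, and the errors can then be absorbed.

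\section{Preliminary bounds}\label{sec:prel}

\subsection{Some operator identities}

For real $w\in\ell^1(\Z^d)$ let $\Lambda_z(w)=\sum_yw(y)\Lambda_{yz}$ and $\Sigma w=\sum_yw(y)$.

\begin{lemma}[Exchange operators]\label{lem:exch}
We have
\begin{equation}\label{eq:cliff}
\{\Lambda_z(w),\Lambda_z(w')\}=(\Sigma w')\Lambda_z(w)+(\Sigma w)\Lambda_z(w')-\sum_{y,y'}w(y)w'(y')\Lambda_{yy'}+2\Lambda_z(ww'),
\end{equation}
and, for $y,y'\ne z$,
\begin{equation}\label{eq:trace}
\tr(P_yQ_zP_{y'})+\tr(P_{y'}Q_zP_y)=\{\Lambda_{yz},\Lambda_{y'z}\}.
\end{equation}
If $w$ is a probability distribution, then
\begin{equation}\label{eq:mono}
\sum_yw(y)P_y^T\le1+\|w\|_\infty,\qquad\sum_yw(y)Q_y^T\ge-\|w\|_\infty .
\end{equation}
Finally,
\begin{equation}\label{eq:move}
\|Q_yc(f)\psi\|\le\|Q_{y'}c(f)\psi\|+4\|f\|\langle k_F(y-y')\rangle\cT^{1/2},
\end{equation}
and $\cT\le C\,\bT(1/k_F)$.
\end{lemma}

\begin{proof}
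The antisymmetrizer of three spins $1/2$ vanishes. Hence
\[
\{\Lambda_{yz},\Lambda_{y'z}\}=\Lambda_{yz}+\Lambda_{y'z}-\Lambda_{yy'}\qquad(y\ne y'),
\]
while $\Lambda_{yz}^2=2\Lambda_{yz}$. Summation gives \eqref{eq:cliff}. For $y\ne y'$, \eqref{eq:trace} follows from the trace formulas for Pauli matrices. For $y=y'$ it follows from $P_yQ_zP_y=\Lambda_{yz}$.

Let $\bar Q=\sum_yw(y)Q_y$. With the auxiliary spin in place of $z$, \eqref{eq:cliff} gives $\bar Q^2\le(1+\|w\|_\infty)\bar Q$, and so $\bar Q\le1+\|w\|_\infty$. Since $P_y^T=\sigma_2Q_y\sigma_2$, this proves \eqref{eq:mono}.

For unitaries we have $\|(1-VW)\Psi\|\le\|(1-V)\Psi\|+\|(1-W)\Psi\|$. Applying this to $P_y=(1-\Lambda_{yy'})P_{y'}(1-\Lambda_{yy'})$ gives \eqref{eq:move}. In the same way, for distinct points $y_0,\dots,y_j$,
\[
\omega(\Lambda_{y_0y_j})^{1/2}\le2\sum_{i=1}^j\omega(\Lambda_{y_{i-1}y_i})^{1/2}.
\]
If $|y|\le1/k_F$, use the chain $0,x,y$ and average over $|x|\le1/k_F$. As $\Phi*\Phi>0$, this gives $\omega(\Lambda_{0y})\le C\bT(1/k_F)$. A general $y$ is reached in at most $C\langle k_Fy\rangle$ such steps.
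\end{proof}

\begin{lemma}[Anticommutators]\label{lem:anti}
If the columns $X,Y$ commute with $\boldsymbol\tau_z$, then
\begin{equation}\label{eq:XY}
\langle X^*\psi^z,Y^*\psi^z\rangle=\sum_{\alpha,\beta}\langle\psi^z_\alpha,\{X_\alpha,Y_\beta^*\}\psi^z_\beta\rangle-\langle Y\psi,P_zX\psi\rangle .
\end{equation}
In particular,
\begin{equation}\label{eq:hole}
\|c(f)^*\psi^z\|^2=\int|\hat f|^2(1-n)+\langle c(f)\psi,Q_zc(f)\psi\rangle .
\end{equation}
Next, let $f^y=w_yg$, where the functions $w_y\ge0$ sum to $1$. Let $X=\sum_yA_yc(f^y)$ with $A_y\in\{1,P_y\}$. Then
\begin{equation}\label{eq:XX}
\Big\|\{X_\alpha,X_\beta^*\}-\sum_{y,y'}\langle f^y,f^{y'}\rangle(A_yA_{y'})_{\alpha\beta}\Big\|\le C\sum_y\|f^y\|^2\le C\sup_y\|w_y\|_\infty\|g\|^2,
\end{equation}
and $\|X_\alpha\|\le C\|g\|$.
\end{lemma}

\begin{proof}
Identity \eqref{eq:XY} holds because $P_z$ exchanges the two spin indices, and \eqref{eq:hole} is the case $X=Y=c(f)$. In \eqref{eq:XX} the terms with $y\ne y'$ cancel exactly, since different spins commute. The double sum equals the $(\alpha,\beta)$ entry of $\sum_xg(x)^2(\sum_yw_y(x)A_y)^2$, which has norm at most $\|g\|^2$. The last claim now follows from $X_\alpha^*X_\alpha\le\{X_\alpha,X_\alpha^*\}$.
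\end{proof}

\subsection{Alignment of electrons and spins}

The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Bounds on kernels]\label{lem:ker}
Let $a$ be a kernel of scale $s\ge1$, and let $p$ be defined with $\ell=s/k_F$. Then $|\partial^j\hat a|\le C_j\ell^{|j|}$ for all multi-indices $j$, and
\begin{equation}\label{eq:L2}
\|a\|^2\le\frac{C\rho}s,\qquad\sum_{x_0}p(x_0)\,a(x-x_0)^2\le\frac{C\rho}s\,p(x).
\end{equation}
For every bounded family of vectors $W(x)$ in a Hilbert space,
\begin{equation}\label{eq:planch}
\sum_{x_0}p(x_0)\Big\|\sum_xa(x-x_0)W(x)\Big\|^2\le C\sum_xp(x)\|W(x)\|^2 .
\end{equation}
\end{lemma}

\begin{lemma}[Alignment]\label{lem:align}
Let $a$ be a kernel of scale $s\ge1$, or let $a=\one_{\{0\}}$ and $\mu/(JS)\le s\le1$. Then
\begin{equation}\label{eq:align}
\|Q_yc(a_x)\psi\|^2\le C\rho s\,\cE\,\langle k_F(x-y)/s\rangle^2 .
\end{equation}
\end{lemma}

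\begin{proof}
Let $a$ be a kernel of scale $s$ with profile $\eta$. By \eqref{eq:move}, \eqref{eq:L2} and translation invariance, it suffices to treat $x=y=0$. Choose $\eta_0\in C_c^\infty(\R;[0,1])$ equal to $1$ on $[-1,1]\cup\supp\eta$. For $s>0$ put
\[
\hat\chi^s=\eta_0(s\xi/\mu),\qquad b(s)=\|Q_0c(\chi^s)\psi\| .
\]
If $s\le1$, then $\hat\chi^s=1$ on $\{\xi\le\mu\}$, so
\[
b(s)\le\|Q_0c_0\psi\|+2\Big(\int_{\xi\ge\mu}n\Big)^{1/2}\le C(\rho\cE)^{1/2}.
\]

Now let $s\ge1$, and let $K\ge1$ be such that $\hat\chi^{s/K}=1$ on $\supp\hat a$. We claim that
\begin{equation}\label{eq:rec}
\|Q_0c(a)\psi\|\le C_1b(s/K)+C_K(\rho s\cE)^{1/2},
\end{equation}
with $C_1$ independent of $K$. The left side equals $\|Q_{x_0}c(a_{x_0})\psi\|$ for every $x_0$. Replace $Q_{x_0}$ by $Q_0$ using \eqref{eq:move}, and take the mean square over $x_0\sim p$. Since $c(a_{x_0})=\sum_xa(x-x_0)c(\chi^{s/K}_x)$, we can apply \eqref{eq:planch} with $W(x)=Q_0c(\chi^{s/K}_x)\psi$. Then replace $Q_0$ by $Q_x$. By \eqref{eq:L2}, each replacement costs at most $C_K(\rho/s)^{1/2}s\cT^{1/2}$. This proves \eqref{eq:rec}.

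Apply \eqref{eq:rec} to $a=\chi^s$ with a large fixed $K\ge4C_1^2$. Iteration gives $b(s)\le C(\rho s\cE)^{1/2}$ for all $s\ge1$. The bound for the original kernel $a$ then follows from \eqref{eq:rec} with $K=1$.

It remains to treat $a=\one_{\{0\}}$. Write $c_x-c_0=c(\chi^1_x-\chi^1)+c(r)$. Then
\[
\|c(r)\psi\|^2\le|x|^2\int_{\xi\ge\mu}|k|^2n\le C\rho k_F^2|x|^2\cK .
\]
We also have $\|Q_0c(\chi^1_x-\chi^1)\psi\|\le Ck_F|x|(\rho\cE)^{1/2}$. For $k_F|x|\ge1$ this is contained in the first part of the proof. For $k_F|x|\le1$, write
\[
\chi^1_x-\chi^1=\sum_{x'}\big(\chi^1(x'-x)-\chi^1(x')\big)\tilde\chi_{x'},
\]
where $\tilde\chi$ is a kernel of scale $1$ whose Fourier transform equals $1$ on $\supp\hat\chi^1$. The coefficients are bounded by $Ck_F^{d+1}|x|\langle k_Fx'\rangle^{-d-2}$, and the first part applies to each $\tilde\chi_{x'}$. Finally, $\|Q_0c_0\psi\|^2=2\rho\mu\cD/(JS)\le2\rho s\cE$. These three bounds give \eqref{eq:align}.
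\end{proof}

We record the consequences for an admissible pair $(t,\kappa)$. If $t'\ge1$, all the $\hat g^y$ are supported in $\{|\xi|\le C_2\mu/t'\}$ for some constant $C_2\ge1$. In this case let $\chi$ be a kernel of scale $t'$ with $\hat\chi=1$ on that set. If $t'<1$, let $\chi=\one_{\{0\}}$. In both cases
\begin{equation}\label{eq:chi}
c(g^y)=\sum_xv^t(x-x_0)\phi(x-y)\,c(\chi_x),\qquad\|Q_yc(\chi_x)\psi\|^2\le C\rho t'\cE\langle(x-y)/\ell'\rangle^2 .
\end{equation}
Let $1\le M\le\ell'$, and let $Y$ be a subset of a coset of $M\Z^d$. Then \eqref{eq:chi} and \eqref{eq:planch} give
\begin{equation}\label{eq:Dsmall}
\E_{x_0}\Big\|\sum_{y\in Y}M^dQ_yc(g^y)\psi\Big\|^2+\sum_{y\in\Z^d}\E_{x_0}\|Q_yc(g^y)\psi\|^2\le C\kappa^{-1}\rho t\cE .
\end{equation}
From \eqref{eq:align} and \eqref{eq:L2} we also get
\begin{equation}\label{eq:size}
\E\|Q_zc(g)\psi\|^2+\cL\le C\rho t\cE .
\end{equation}

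\section{The Pauli principle for electrons with reversed spin}\label{sec:pauli}

This section carries out Step 1.

\begin{proposition}[Electrons with reversed spin]\label{pro:pauli}
For admissible $(t,\kappa)$,
\[
\E\langle c(g)\psi,Q_zc(g)\psi\rangle\le\cL+C\kappa^{-1/2}\rho t\cE .
\]
\end{proposition}

We shall use the parameters
\[
\delta=\kappa^{-4d-2},\qquad N=\lceil\kappa^{8d+8}\rceil,\qquad M=\lceil(2N+1)^{1/d}\rceil,\qquad\gamma=(M/\ell')^d .
\]
By \eqref{eq:adm} we have $M\le\ell'$ and $N\gamma\le C\kappa^{17d+16}\ell^{-d}\le C/\kappa$.

\subsection{Sampling of spins}

Choose distinct cosets $L_0,\dots,L_{2N}$ of $M\Z^d$ uniformly at random. On each coset, $\tilde\pi=M^d\pi$ is a probability distribution, and $\|\tilde\pi\|_\infty\le C\gamma$. Given the cosets, draw the sites
\[
z'\in L_0,\qquad y_i\in L_{2i-1},\qquad z_i\in L_{2i}\qquad(1\le i\le N)
\]
independently according to $\tilde\pi$. Draw $r\in\{1,\dots,N\}$ uniformly, and set $L=L_{2r-1}$ and $z=z_r$. All these choices are independent of $x_0$. The site $z$ has law $\pi$, as required. Given $z$, the coset $L$ is uniform among the $M^d-1$ cosets not containing $z$.

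For $y\in L$ let $f^y=M^dg^y$, so that $\sum_{y\in L}f^y=g$. Define
\[
X=\sum_{y\in L}P_yc(f^y),\qquad G=\sum_{y,y'\in L}\langle f^y,f^{y'}\rangle\tr(P_yQ_zP_{y'}).
\]
Since $c(g)-X=\sum_{y\in L}Q_yc(f^y)$, the bounds \eqref{eq:Dsmall} and \eqref{eq:size} imply
\begin{equation}\label{eq:cX}
\E\langle c(g)\psi,Q_zc(g)\psi\rangle\le\E\,\omega(X^*Q_zX)+C\kappa^{-1/2}\rho t\cE .
\end{equation}
By \eqref{eq:trace} and \eqref{eq:cliff},
\[
0\le G=\sum_xg(x)^2\Big(\sum_{y\in L}M^d\phi(x-y)\Lambda_{yz}\Big)^2\le(1+C\gamma)\sum_{y\in L}\langle g,f^y\rangle\Lambda_{yz}.
\]
Averaging over $L$ for given $z$, we obtain
\begin{equation}\label{eq:G}
\E\,\omega(G)\le\frac{1+C\gamma}{1-M^{-d}}\,\cL\le\cL+C\kappa^{-1}\rho t\cE .
\end{equation}

It remains to compare $X^*Q_zX$ with $G$. We test all pairs except the $r$-th one, by means of the projection
\[
\Pi=\Pi_r=\prod_{i\ne r}\big(1-\tfrac12\Lambda_{y_iz_i}\big).
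\]
It commutes with $X$, $Q_z$, $G$ and $\boldsymbol\tau_{z'}$, which involve other spins. We need two properties of $\Pi$:
\begin{equation}\label{eq:test}
\E\|(1-\Pi)\psi\|^2\le CNt^2\cT,\qquad\sum_{r=1}^N\Pi_r\,\tfrac12\Lambda_{y_rz_r}\le1 .
\end{equation}
The first is a union bound. The second holds because its left side is the projection onto the event that exactly one pair is a singlet.

\subsection{The case of a failed test}

\begin{lemma}\label{lem:fail}
We have $\E\langle(1-\Pi)\psi,(X^*Q_zX-G)(1-\Pi)\psi\rangle\le C\kappa^{-1}\rho t\cE$.
\end{lemma}

\begin{proof}
We first average over $z$ alone, on which neither $\Pi$ nor $X$ depends. The entries of $\bar Q=\sum_{z\in L_{2r}}\tilde\pi(z)Q_z$ commute with $X$. Therefore
\[
X^*\bar QX=\sum_{\alpha,\beta}\bar Q_{\alpha\beta}\{X_\alpha^*,X_\beta\}-\sum_{\alpha,\beta}X_\beta(\bar Q^T)_{\beta\alpha}X_\alpha^* .
\]
By \eqref{eq:XX}, the first sum differs from $\E_zG$ by at most $C\gamma\|g\|^2$ in norm. By \eqref{eq:mono} and $\|X_\alpha\|\le C\|g\|$, the second sum is at least $-C\gamma\|g\|^2$. Hence
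\[
\E_z(X^*Q_zX-G)\le C\gamma\rho/t .
\]
The claim follows from the first bound in \eqref{eq:test} and $N\gamma\le C/\kappa$.
\end{proof}

\subsection{The case of a successful test}

\begin{lemma}\label{lem:pass}
We have $\E\langle\Pi\psi,(X^*Q_zX-G)\Pi\psi\rangle\le C\kappa^{-1}\rho t\cE$.
\end{lemma}

\begin{proof}
For $y\in L$, define vectors $\Psi_{y\alpha}\in\C^2\otimes\fH$ by their components
\[
(\Psi_{y\alpha})_\nu=2^{-1/2}(Q_zP_y)_{\nu\alpha}\Pi\psi,
\]
and write $\Psi_y=(\Psi_{y\uparrow},\Psi_{y\downarrow})$. They do not depend on $x_0$ or $z'$. Since $Q_z^2=2Q_z$,
\begin{align}
\langle\Pi\psi,X^*Q_zX\Pi\psi\rangle&=\sum_{y,y'}\sum_{\alpha,\beta}\langle\Psi_{y\alpha},c_\alpha(f^y)^*c_\beta(f^{y'})\Psi_{y'\beta}\rangle,\label{eq:I}\\
\langle\Pi\psi,G\Pi\psi\rangle&=\sum_{y,y'}\langle f^{y'},f^y\rangle\langle\Psi_y,\Psi_{y'}\rangle .\label{eq:I0}
\end{align}
If an operator $A$ on $\fH$ commutes with $\Pi$, $\boldsymbol\tau_y$ and $\boldsymbol\tau_z$, then $P_yQ_zP_y=\Lambda_{yz}$ gives
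\begin{equation}\label{eq:APsi}
\|A\Psi_y\|^2=2\langle A\psi,\Pi\Lambda_{yz}A\psi\rangle .
\end{equation}

\emph{Splitting in momentum.} Let $s_0=\max\{1,t'/C_2\}$ and $s_1=2t/\delta$. Define the Fourier multipliers
\[
\theta_-=c_\zeta\int_{s_0}^{s_1}\hat v^s\,\frac{ds}s,\qquad\theta_0=(1-\theta_-)\one_{\{|\xi|\le\delta\mu/t\}},\qquad\theta_+=\one_{\{\xi>\delta\mu/t\}},
\]
where $c_\zeta^{-1}=\int_1^2\zeta(s)\,ds/s$. Then $0\le\theta_-\le1$, and $\theta_-+\theta_0+\theta_+=1$ on the support of every $\hat f^y$. Hence
\begin{equation}\label{eq:split}
c(f^y)=c(\theta_0f^y)+c(\theta_+f^y)+Q_{z'}c(\theta_-f^y)+P_{z'}c(\theta_-f^y).
\end{equation}
Let $E(f)$ be the list of the six operators
\[
c_\alpha(\theta_+f),\qquad(Q_{z'}c(\theta_-f))_\alpha,\qquad(P_{z'}c(\theta_-f))_\alpha^*\qquad(\alpha\in\{\uparrow,\downarrow\}).
\]
We write $\|E(f)\Psi\|^2$ for the sum of the six squared norms. These operators detect particles, reversed spins and holes, respectively.

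Insert \eqref{eq:split} for the factor $c_\alpha(f^y)^*$ in \eqref{eq:I}. The first term is bounded in norm, and the next two are moved onto $\Psi_{y\alpha}$. The last one is moved to the right, using
\[
\{(P_{z'}c(f))^*_\alpha,c_\beta(f')\}=\langle f',f\rangle(P_{z'})_{\beta\alpha}.
\]
Thus \eqref{eq:I} equals $\mathrm I+\mathrm{II}$, where
\[
\mathrm I=\sum_{y,y'}\langle f^{y'},\theta_-f^y\rangle\langle\Psi_y,P_{z'}^T\Psi_{y'}\rangle
\]
and
\[
|\mathrm{II}|\le C\sum_{y,y'}\|f^{y'}\|\Big(\|\theta_0f^y\|\|\Psi_y\|\|\Psi_{y'}\|+\|E(f^y)\Psi_y\|\|\Psi_{y'}\|+\|\Psi_y\|\|E(f^y)\Psi_{y'}\|\Big).
\]

\emph{The main term.} The matrices $\langle f^{y'},\theta_-f^y\rangle$ and $\langle f^{y'},(1-\theta_-)f^y\rangle$ are positive semidefinite. By \eqref{eq:mono} and \eqref{eq:I0}, it follows that
\[
\E_{z'}\mathrm I\le(1+C\gamma)\langle\Pi\psi,G\Pi\psi\rangle .
\]
By \eqref{eq:G} and \eqref{eq:size}, the term proportional to $\gamma$ contributes at most $C\kappa^{-1}\rho t\cE$.

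\emph{The remainder.} The decay of $p$ and $\Phi$ gives
\[
p(x)M^{2d}\phi(x-y)^2\le C\kappa^{2d}\tilde\pi(y)^2\pi(x).
\]
Hence \eqref{eq:L2} and \eqref{eq:planch} imply, for every $\Psi$ independent of $x_0$,
\begin{gather*}
\E_{x_0}\|f^y\|^2\le C\kappa^{2d}\tilde\pi(y)^2\frac\rho t,\qquad\E_{x_0}\|\theta_0f^y\|^2\le C\kappa^{2d}\tilde\pi(y)^2\frac{\delta\rho}t,\\
\E_{x_0}\|E(f^y)\Psi\|^2\le C\kappa^{2d}\tilde\pi(y)^2\sum_x\pi(x)\|E(\one_{\{x\}})\Psi\|^2 .
\end{gather*}
A sum over $y\in L$ with weight $\tilde\pi$ is an expectation over $y_r$. The Cauchy--Schwarz inequality therefore yields
\begin{equation}\label{eq:II}
\E|\mathrm{II}|\le C\kappa^{2d}\Big(\delta^{1/2}\frac\rho t\,\mathcal A+\Big(\frac\rho t\,\mathcal A\,\mathcal B\Big)^{1/2}\Big),
\end{equation}
where
\[
\mathcal A=\E\|\Psi_{y_r}\|^2,\qquad\mathcal B=\sum_x\pi(x)\,\E\|E(\one_{\{x\}})\Psi_{y_r}\|^2 .
\]
By \eqref{eq:APsi} we have $\mathcal A\le Ct^2\cT$. The operators $E(\one_{\{x\}})$ do not depend on $r$. We can thus average \eqref{eq:APsi} over $r$ and use the second bound in \eqref{eq:test} to gain a factor $1/N$:
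\begin{equation}\label{eq:gain}
\mathcal B\le\frac4N\sum_x\pi(x)\,\E\|E(\one_{\{x\}})\psi\|^2 .
\end{equation}

We now bound the right side. The particle operators contribute at most $\rho t\cK/\delta$. For the other four, note that
\[
\sum_\alpha\|(P_{z'}c(f))_\alpha^*\psi\|^2=2\|c(f)^*\psi^{z'}\|^2 .
\]
For $f=v^s_x$ with $s_0\le s\le s_1$, \eqref{eq:hole} and \eqref{eq:align} give
\[
\|c(f)^*\psi^{z'}\|^2+\|Q_{z'}c(f)\psi\|^2\le\rho|h(s)|+C\rho s\cE\kappa^2\langle(x-z')/\ell\rangle^2 .
\]
We integrate over $s$ with the Cauchy--Schwarz inequality. Since $\log(s_1/s_0)\le C\kappa$ and $\int_1^{s_1}|h(s)|\,ds/s\le s_1\cV$, we obtain
\[
\|E(\one_{\{x\}})\psi\|^2\le C\kappa^3\delta^{-1}\rho t\cE\langle(x-z')/\ell\rangle^2 .
\]
So $\mathcal B\le C\kappa^{4d+5}N^{-1}\rho t\cE$. With our choice of $\delta$ and $N$, \eqref{eq:II} becomes $\E|\mathrm{II}|\le C\kappa^{-1}\rho t\cE$.
\end{proof}

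\subsection{Conclusion of Proposition~\ref{pro:pauli}}

Since $\Pi$ commutes with $X^*Q_zX-G$, Lemmas~\ref{lem:fail} and~\ref{lem:pass} give
\[
\E\,\omega(X^*Q_zX)\le\E\,\omega(G)+C\kappa^{-1}\rho t\cE .
\]
Together with \eqref{eq:cX} and \eqref{eq:G}, this proves the proposition.\qed

\section{Holes and spin stiffness}\label{sec:stiff}

We turn to Steps 2 and 3, using the operators $B$ and $D$ of Definition~\ref{def:B}.

\subsection{Lower bound on the hole density}

\begin{proposition}[Holes]\label{pro:holes}
For admissible $(t,\kappa)$,
\[
h(t)\ge\cR(t,\kappa)+\frac{\|v^t\|^2}{2\rho}\,\bT(\ell')-C\kappa^{-1/2}t\cE .
\]
\end{proposition}

\begin{proof}
Call a term \emph{small} if it is bounded by $C\kappa^{-1/2}\rho t\cE$. We expand
\begin{equation}\label{eq:three}
\|B^*\psi^z\|^2=\|c(g)^*\psi^z\|^2-2\operatorname{Re}\langle D^*\psi^z,c(g)^*\psi^z\rangle+\|D^*\psi^z\|^2 .
\end{equation}
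By \eqref{eq:hole} and Proposition~\ref{pro:pauli}, the first term has expectation at most $\rho h(t)+\cL$, up to a small term.

For the second term we use \eqref{eq:XY} and $\langle\psi^z,Q_y\psi^z\rangle=\omega(\Lambda_{yz})$. This gives
\[
\E\langle D^*\psi^z,c(g)^*\psi^z\rangle=\cL+\E\langle Q_zc(g)\psi,D\psi\rangle-\E\langle c(g)\psi,D\psi\rangle .
\]
The middle term is small by \eqref{eq:Dsmall} and \eqref{eq:size}. The same bounds, with $Q_z=Q_z^2/2$, allow us to add the missing summand $y=z$ to $D$ in the last term at a small cost. By \eqref{eq:chi} and translation invariance, the completed sum is
\[
\sum_y\langle c(g)\psi,Q_yc(g^y)\psi\rangle=\frac12\sum_y\phi(y)\langle Q_yc(v^t*v^t)\psi,Q_yc(\chi)\psi\rangle .
\]
As $v^t*v^t$ is a kernel of scale $t$, Lemma~\ref{lem:align} bounds this by $C\rho(tt')^{1/2}\cE$, which is small.

For the third term, write $D=\sum_{y\ne z}D^y$ with $D^y=Q_yc(g^y)$. If $y\ne y'$, then \eqref{eq:XY} gives
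\[
\langle(D^y)^*\psi^z,(D^{y'})^*\psi^z\rangle=\langle g^y,g^{y'}\rangle\langle\Lambda_{yz}\psi,\Lambda_{y'z}\psi\rangle-\langle D^{y'}\psi,P_zD^y\psi\rangle .
\]
On the diagonal we use $\|(D^y)^*\psi^z\|^2\le2\|g^y\|^2\|\Lambda_{yz}\psi\|^2$. Hence
\[
\|D^*\psi^z\|^2\le\sum_xg(x)^2\|\Lambda_z(\phi_x)\psi\|^2+\sum_y\|g^y\|^2\|\Lambda_{yz}\psi\|^2+\|D\psi\|^2+\sum_y\|D^y\psi\|^2 .
\]
The last two terms have small expectation by \eqref{eq:Dsmall}. The second has expectation at most $2\|\phi\|_\infty\cL$, which is small by \eqref{eq:adm} and \eqref{eq:size}. By \eqref{eq:cliff}, the first has expectation at most
\[
(1+\|\phi\|_\infty)\cL-\tfrac12\|v^t\|^2\,\bT(\ell').
\]
When the three estimates are added in \eqref{eq:three}, the terms $\cL-2\cL+\cL$ cancel.
\end{proof}

\subsection{Spin waves as particle-hole pairs}

From now on we take $\kappa(t)=\kappa_0t^{1/34}$ and $\cR(t)=\cR(t,\kappa(t))$, with $\kappa_0\ge2$. All pairs $(t,\kappa(t))$ are admissible provided
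\begin{equation}\label{eq:regime}
k_F\le\kappa_0^{-34},\qquad JS\ge\kappa_0\mu .
\end{equation}

\begin{proposition}[Stiffness]\label{pro:stiff}
Let $K\ge2$, let $\kappa_0$ be large enough depending on $K$, and assume \eqref{eq:regime}. Then
\[
\bT\Big(\frac1{k_F}\Big)\le\bT\Big(\frac1{Kk_F}\Big)+C_K\Big(\int_4^\infty\cR(t)\frac{dt}{t^2}+\cK+k_F^d\cT\Big),
\]
where $C_K$ does not depend on $\kappa_0$.
\end{proposition}

\begin{proof}
For $t\ge4$ consider the annulus $\Omega_t=\{4K/\ell\le|q|\le8K/\ell\}$. Let $q\in\Omega_t$ and $k\in\supp\hat v^t$, with $k\cdot q\ge|k||q|/2$. Then $|k|\ge k_F/\sqrt2$, and since $k_F$ is small,
\[
\varepsilon(k+q)-\varepsilon(k)\ge\tfrac12k_F|q|\ge4\mu/t .
\]
Consequently $\mu/t\le\xi(k+q)\le C_3K^2\mu/t$ for some constant $C_3$.

Define the particle kernel by $\hat u^t=\eta(t\xi/\mu)$, where $0\le\eta\in C_c^\infty((1/2,\infty))$ equals $1$ on $[1,C_3K^2]$. The Fourier transform $\Gamma_t=\hat u^t*\hat v^t$ of the product $u^tv^t$ then satisfies
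\begin{equation}\label{eq:bubble}
\Gamma_t\ge c\rho/t\quad\text{on }\Omega_t,\qquad|\partial^j\Gamma_t|\le C_{K,j}\ell^{|j|}\rho/t .
\end{equation}
Moreover,
\begin{equation}\label{eq:uK}
\|u^t\|^2\le C_K\frac\rho t,\qquad\int_4^\infty\|c(u^t)\psi\|^2\frac{dt}{t^2}\le C_K\rho\cK .
\end{equation}

Let $\varphi=(u^tv^t)*\phi$. Since $\langle u^t_{x_0},g\rangle=0$ and $\langle u^t_{x_0},g^y\rangle=\varphi(y-x_0)$, we have
\[
\{c_\alpha(u^t_{x_0}),B_\beta^*\}=-\sum_{y\ne z}\varphi(y-x_0)(Q_y)_{\alpha\beta}.
\]
Apply this identity to $\psi^z_\beta$ and sum over $\beta$. With $\|B_\beta\|\le C\|g\|$ from Lemma~\ref{lem:anti}, we get
\begin{equation}\label{eq:magnon}
\|\Lambda_z(\varphi_{x_0})\psi\|\le C_K(\rho/t)^{1/2}\big(\|B^*\psi^z\|+\|c(u^t)\psi\|\big).
\end{equation}

Now let $a$ be real and even, with $\supp\hat a\subset\Omega_t$ and $|\partial^j\hat a|\le C_{K,j}\ell^{|j|}$. For large $\kappa_0$ we have $\hat\phi\ge1/2$ on $\Omega_t$. By \eqref{eq:bubble}, we can thus write $a=\sum_{x_0}a'(x_0)\varphi_{x_0}$, where $\hat a'=\hat a/(\Gamma_t\hat\phi)$. Integration by parts shows that $|a'|\le C_K(t/\rho)\,p$. Hence \eqref{eq:magnon} implies
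\[
\E\|\Lambda_z(a)\psi\|^2\le C_Kt\big(\cR(t)+\rho^{-1}\|c(u^t)\psi\|^2\big).
\]
Let $b$ be a second function of this type. Since $\Sigma a=\Sigma b=0$, \eqref{eq:cliff} gives
\begin{align}
\Big|\sum_y(a*b)(y)\,\omega(\Lambda_{0y})\Big|&\le2\,\E\|\Lambda_z(a)\psi\|\|\Lambda_z(b)\psi\|+2\,\E\,\omega(\Lambda_z(|ab|))\nonumber\\
&\le C_K\Big(t\cR(t)+\frac t\rho\|c(u^t)\psi\|^2+\ell^{-d}t^2\cT\Big).\label{eq:ab}
\end{align}

Finally, $\bT(1/k_F)-\bT(1/(Kk_F))=\sum_yw(y)\,\omega(\Lambda_{0y})$, where
\[
\hat w(q)=\hat\Phi(q/k_F)^2-\hat\Phi(q/(Kk_F))^2 .
\]
This function is supported in $|q|\le Kk_F$ and vanishes to second order at $q=0$. Therefore \eqref{eq:ab} applies to
\[
\hat a^t(q)=\zeta\big(\ell|q|/(4K)\big),\qquad\hat b^t(q)=t^2\hat w(q)\,\hat a^t(q).
\]
We have $w=c'\int_4^\infty a^t*b^t\,t^{-3}dt$ in $\ell^1(\Z^d)$, with $1/c'=\int_1^2\zeta(s)^2ds/s$. Integrating \eqref{eq:ab} against $t^{-3}dt$ and using \eqref{eq:uK} completes the proof.
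\end{proof}

\section{Conclusion of Theorem~\ref{thm}}\label{sec:concl}

Let $K\ge2$, let $\kappa_0\ge8K$ be as in Proposition~\ref{pro:stiff}, and assume \eqref{eq:regime}. Proposition~\ref{pro:holes} gives
\[
h(t)\ge\cR(t)-C\kappa_0^{-1/2}t^{1-1/68}\cE,\qquad\cR(t)\ge0 .
\]
The error is integrable against $t^{-2}dt$. Together with \eqref{eq:Delta}, this shows that
\begin{equation}\label{eq:c1}
\cK+\cD+\cV\le\Delta+C\kappa_0^{-1/2}\cE,\qquad\int_1^\infty\cR(t)\frac{dt}{t^2}\le\cV+C\kappa_0^{-1/2}\cE .
\end{equation}

We apply Proposition~\ref{pro:holes} once more, now to the admissible pairs $(t,Kt)$ with $4\le t\le8$. For these pairs $\ell'=1/(Kk_F)$ and $\|v^t\|^2\ge c\rho$. Averaging over $t$ yields
\begin{equation}\label{eq:c2}
\bT\big(1/(Kk_F)\big)\le C\cV+CK^{-1/2}\cE .
\end{equation}
Recall from Lemma~\ref{lem:exch} that $\cT\le C\bT(1/k_F)$. Combining this with Proposition~\ref{pro:stiff}, \eqref{eq:c1} and \eqref{eq:c2}, we arrive at
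\[
\cE\le C_K\Delta+\Big(CK^{-1/2}+C_K\big(\kappa_0^{-1/2}+k_F^d\big)\Big)\cE .
\]
Choose first $K$ and then $\kappa_0$ so large that the bracket is at most $1/2$ whenever \eqref{eq:regime} holds. This fixes $C_0=\kappa_0$ and $\rho_0$. Since $\cE<\infty$, we conclude that $\cE\le C\Delta$. In particular $\cT\le C\Delta$, which is \eqref{eq:main}, and $\Delta\ge0$. So all mixtures of the $\omega_{\mathbf n}$ are ground states.

Conversely, let $\omega$ be a ground state. Then $\cE=0$. Hence $n=0$ outside $F$ and $\Lambda_{yz}\psi=0$ for all $y,z$. By Lemma~\ref{lem:align}, $Q_yc_x\psi=0$ for all $x,y$. Now \eqref{eq:hole} shows that $n\le1$, and since $\int n=\rho$ we get $n=\one_F$. Using \eqref{eq:hole} again, we find $c(f)^*\psi^z=0$ whenever $\hat f$ is supported in $F$.

By the mean ergodic theorem, the averages of $\boldsymbol\tau_y$ over large cubes converge strongly. Their limit $\mathbf m$ is a vector of commuting operators that commute with all observables. Averaging the identities above over $y$ gives
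\[
\mathbf m\cdot\boldsymbol\tau_z\,\psi=\psi,\qquad\mathbf m\cdot\boldsymbol\sigma\,c_x\psi=c_x\psi .
\]
The first identity shows that $|\mathbf m|=1$. Decompose $\omega$ according to the joint spectrum of $\mathbf m$. In almost every component, labeled by $\mathbf n$, the spins $\boldsymbol\tau_z$ point along $\mathbf n$. By symmetry, so do the other constituents of $\bS_z$. All electron orbitals with spin $-\mathbf n$ are empty. The orbitals with spin $\mathbf n$ are empty outside $F$ and filled inside $F$. These properties characterize $\omega_{\mathbf n}$, and the proof of Theorem~\ref{thm} is complete.\qed

\appendix

\section{Bounds on the kernels}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:ker}]
On the support of $\hat a$ we have $|k|\le Ck_F$ and $|\nabla\xi|\le Ck_F$. All higher derivatives of $\xi$ are bounded. Thus the first derivatives of $s\xi/\mu$ are at most $C\ell$, and the higher ones are at most $C_js/\mu\le C_j\ell^2$. The chain rule gives $|\partial^j\hat a|\le C_j\ell^{|j|}$.

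The support of $\hat a$ has measure at most $C\rho/s$. By Plancherel's theorem,
\[
\sum_xa(x)^2\langle x/\ell\rangle^{4m}\le C\rho/s .
\]
Since $p(x_0)\le Cp(x)\langle(x-x_0)/\ell\rangle^{4m}$, this implies \eqref{eq:L2}.

Inequality \eqref{eq:planch} says that $p^{1/2}\hat a\,p^{-1/2}$ is a bounded operator on $\ell^2(\Z^d)$, where $\hat a$ acts as a Fourier multiplier. Its adjoint is $\langle x/\ell\rangle^{2m}\hat a\,\langle x/\ell\rangle^{-2m}$. The weight $\langle x/\ell\rangle^{2m}$ is a polynomial in $x/\ell$, and $x$ acts as $i\nabla_k$. By the Leibniz rule, the adjoint is a finite linear combination of the operators
\[
(\ell^{-|j|}\partial^j\hat a)\,(x/\ell)^{j'}\langle x/\ell\rangle^{-2m},\qquad|j|+|j'|\le2m .
\]
Each of these has norm at most $C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} P.~W. Anderson and H. Hasegawa, Considerations on double exchange, Phys. Rev. 100 (1955), 675.

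\bibitem{Ber} F.~A. Berezin, Covariant and contravariant symbols of operators, Izv. Akad. Nauk SSSR Ser. Mat. 36 (1972), 1134.

\bibitem{BE} R.~E. Brunton and D.~M. Edwards, J. Phys.: Condens. Matter 10 (1998), 5421.

\bibitem{CHN} M.~R. Christiansen, C. Hainzl and P.~T. Nam, The correlation energy of the electron gas in the mean-field regime, arXiv:2405.01386.

\bibitem{DHM} E. Dagotto, T. Hotta and A. Moreo, Colossal magnetoresistant materials: the key role of phase separation, Phys. Rep. 344 (2001), 1.

\bibitem{dG} P.-G. de Gennes, Effects of double exchange in magnetic crystals, Phys. Rev. 118 (1960), 141.

\bibitem{FLU} J.~K. Freericks, E.~H. Lieb and D. Ueltschi, Segregation in the Falicov--Kimball model, Commun. Math. Phys. 227 (2002), 243.

\bibitem{GHNS1} E.~L. Giacomelli, C. Hainzl, P.~T. Nam and R. Seiringer, The Huang--Yang formula for the low-density Fermi gas: upper bound, arXiv:2409.17914.

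\bibitem{GHNS2} E.~L. Giacomelli, C. Hainzl, P.~T. Nam and R. Seiringer, The Huang--Yang conjecture for the low-density Fermi gas, arXiv:2505.22340.

\bibitem{Kubo} K. Kubo, Note on the ground states of systems with the strong Hund-coupling, J. Phys. Soc. Jpn. 51 (1982), 782.

\bibitem{LY} P. Li and S.-T. Yau, On the Schr\"odinger equation and the eigenvalue problem, Commun. Math. Phys. 88 (1983), 309.

\bibitem{LLW} Y. Li, E.~H. Lieb and C. Wu, Exact results for itinerant ferromagnetism in multiorbital systems on square and cubic lattices, Phys. Rev. Lett. 112 (2014), 217201.

\bibitem{Mie} A. Mielke, Ferromagnetic ground states for the Hubbard model on line graphs, J. Phys. A 24 (1991), L73.

\bibitem{Nag} Y. Nagaoka, Ferromagnetism in a narrow, almost half-filled $s$ band, Phys. Rev. 147 (1966), 392.

\bibitem{Ren} R. Renner, Symmetry of large physical systems implies independence of subsystems, Nature Phys. 3 (2007), 645.

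\bibitem{STU} M. Sigrist, H. Tsunetsugu and K. Ueda, Rigorous results for the one-electron Kondo-lattice model, Phys. Rev. Lett. 67 (1991), 2211.

\bibitem{TT} A. Tanaka and H. Tasaki, Metallic ferromagnetism supported by a single band in a multi-band Hubbard model, J. Stat. Phys. 163 (2016), 1049.

\bibitem{Tas95} H. Tasaki, Ferromagnetism in Hubbard models, Phys. Rev. Lett. 75 (1995), 4678.

\bibitem{Tas} H. Tasaki, \emph{Physics and Mathematics of Quantum Many-Body Systems}, Springer, 2020.

\bibitem{Zen} C. Zener, Interaction between the $d$-shells in the transition metals. II, Phys. Rev. 82 (1951), 403.

\end{thebibliography}

\end{document}
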